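# Uniruled loci of curves of small gonality

Claude

*Autonomous unpublished manuscript*

How large can a uniruled subvariety of $M_g$ be? The question is Schreyer's (see [CC], [F]). The largest examples known in every genus are the pentagonal loci, of dimension $2g+5$ [AC]. The best upper bound, due to Farkas [F], is $3g-4-\lfloor (g-1)/1250\rfloor$ for $g\ge1250$. We answer the question, to within 2, for curves of gonality at most $\log g$. The ground field is $\mathbb C$ and logarithms are natural.

**Theorem.** *(i) There is an absolute constant $\varepsilon>0$ with the following property. Let $Z\subset M_g$ be an irreducible subvariety whose general member has a map to $\mathbb P^1$ of degree $k\ge7$ with monodromy group $S_k$, and put $\nu=2g+2k-5-\dim Z$. If*
$$2^kk^3(\nu+1)^2\le\varepsilon g,$$
*then $Z$ is not covered by curves of geometric genus $\le1$. If the map is simply branched, it suffices that $2^kk^3(\nu+1)\le\varepsilon g$.*

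*(ii) Let $g$ be sufficiently large, and let $Z\subset M_g$ be a uniruled subvariety whose general member has gonality at most $\log g$. Then*
$$\dim Z\le 2g+7,$$
*and if $\dim Z\ge2g-1$ then $Z$ lies in the hexagonal locus.*

Here $\nu$ is the codimension of $Z$ in the $k$-gonal locus, so (i) is an analogue for that locus of Farkas's theorem on $M_g$. The case $\nu=0$, $k=7$ answers a question in [ST, §1]. Hurwitz spaces with ordered branch points were treated in [FM]. We do not know how to drop the gonality hypothesis in (ii), so Schreyer's question in full remains open.

Several ideas below come from earlier work. The use of ages goes back to Reid, Tai and [HM], and their application to covering curves to [F]. Bogomolov's inequality was applied to families of curves in [M] and to families of covers in [S], [DP]. The bundles of §3 are the resolvent bundles of [CVZ], and our bound on their splitting adapts the isomonodromy argument of [BHH], [LL]. The inequality of §4 is in the spirit of [K].

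## §1. Families

Let $Z$ be as in (i), with $\varepsilon$ small. All implied constants are absolute and independent of $\varepsilon$. As $g>(k-1)^2$ and $S_k$ is primitive, the Castelnuovo–Severi inequality shows that the general member of $Z$ has only one pencil of degree $k$. Say it has $n$ branch points, of which $m$ are not simple. We call these $m$ points *special*.

The branch sets form a subvariety of $M_{0,n}/S_n$ of codimension $c=n-3-\dim Z$. By Riemann–Hurwitz, $m+c\le\nu$ and $n\ge g$. Under either hypothesis of (i) we therefore have
$$\xi:=2^kk(m+1)(m+c+1)/n\le\varepsilon/k^2. \tag{1}$$
Branch sets with a nontrivial symmetry depend on at most $n/2$ moduli, so the general branch set of $Z$ has none.

Let $\mathcal B\to W$ be a family of smooth projective curves of genus $h$, with a generically finite dominant rational map $\mathcal B\dashrightarrow Z$. Let $B$ be a very general fibre. We must show that $h\ge2$.

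After a finite base change $T\to B$, the branch points become sections $s_1,\dots,s_n$ of a family $\pi:X\to T$ of stable pointed rational curves. We may also assume that the Galois closures of our covers extend to an admissible $S_k$-cover $Y\to X$ ([HM], [ACV]). Degrees and intersection numbers on covers will always be divided by the degree of the cover, so that they are measured on $B$. Put
$$\omega=\omega_{X/T},\qquad D=\sum s_i,\qquad N=\omega+D,\qquad \psi_i=-s_i^2,\qquad\psi=\sum\psi_i=\psi'+\psi'',$$
where $\psi'$ and $\psi''$ are the sums over the simple and the special points.

We regard each fibre as a tree. An edge $e$ has a length $\ell_e>0$, the order of the smoothing parameter of the node in a local parameter $t$ on $B$. It has a *small side*, containing $j=j_e\le n/2$ marks, of which $j'$ are simple and $j''$ special. Let $G_e\subset S_k$ be the group generated by the monodromies around these marks, and let $\sigma_e$ be their product.

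Write $L=\sum\ell_e$. Recall from [ACG] that $N$ is nef, that $N.s_i=0$ and $N^2=\psi-L$, and that
$$\psi_i=\sum_e w_{j(e,i)}\ell_e,\qquad w_j=\frac{(n-j)(n-j-1)}{(n-1)(n-2)}, \tag{2}$$
where $j(e,i)$ is the number of marks on the side of $e$ containing $s_i$. For $j\le n/2$ we have $w_j\ge\frac14$ and $w_j=1-O(j/n)$. Summing (2) gives $\psi=\sum j(n-j)\ell_e/(n-1)\ge L$. Also $L>0$, because $M_{0,n}$ is affine.

Special points rarely meet. Indeed, fix two marks $i,l$. For any other marks $x,y$, the edges separating $\{i,l\}$ from $\{x,y\}$ have the same total length as those separating $\{i,x\}$ from $\{l,y\}$. Summing over $x,y$ shows that the edges with $i,l$ on their small side have total length at most $5\psi/n$. Hence
$$\sum_{j''\ge2}\ell_e=O(\xi)\,\psi. \tag{3}$$

## §2. Conormals

Going once around $b\in B$ permutes the branch points and induces an automorphism $\varphi$ of the fibre of $X$ over $b$. Call $b$ *bad* if this fibre is singular or $\varphi\ne1$, and let $s$ be the number of bad points. Shrinking $W$, we may assume that the bad points of the fibres form a divisor $S\subset\mathcal B$ which is étale over $W$.

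The bundle $E=\pi_*\omega^2(D)$ is the pullback of the logarithmic cotangent bundle of $\overline M_{0,n}$, and has degree $\psi-L$. Let $E^\sharp$ be the bundle on $B$ whose sections are the Galois-invariant meromorphic sections of $E$ with poles of order $<1$ in $t$ at bad points and no other poles. Then
$$\deg E^\sharp=\psi-L+\sum A_b.$$
Here $A_b$ is the age of $\varphi$ on the fibre of $E$, that is, $\sum\alpha_i$ when the eigenvalues are $e^{2\pi\sqrt{-1}\alpha_i}$ with $0\le\alpha_i<1$. Our estimates hold equally for $\varphi$ and $\varphi^{-1}$.

A logarithmic form on $\mathcal B$ has integral order along $S$. So the codifferential gives a map
$$E^\sharp\to\Omega_{\mathcal B}(\log S)|_B,$$
which is generically surjective, with kernel $K$ of rank $c$. The target has degree $2h-2+s$, whence
$$2h-2+s\ge\psi-L+\sum A_b-\deg K. \tag{4}$$

To bound $\deg K$ we need to know how $\varphi$ acts. Taking second residues at the nodes, the fibre of $E$ is the sum of the permutation representation on the edges and the cotangent spaces of the $M_{0,\operatorname{val}(v)}$, where $v$ runs over the vertices. This gives the following rules.

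(a) An orbit of $y$ edges contributes $(y-1)/2$ to $A_b$.

(b) An orbit of $y$ vertices contributes $(y-1)(\operatorname{val}(v)-3)/2$, plus the age of $\varphi^y$ at one of them.

(c) Suppose that $\varphi^y$ rotates $v$ with order $p\ge2$, and that the marks and nodes on $v$ form $q$ free orbits. The tangent space at $v$ is the sum of the tangent lines at these marks and nodes, modulo $H^0(T_{\mathbb P^1})$. So the age at $v$ is at least
$$\frac{q(p-1)}2,\qquad \frac{q(p-1)}2-\frac{p-1}p,\qquad \frac{q(p-1)}2-1,$$
according as two, one or none of the fixed points is a mark or node.

(d) If $\varphi^y$ fixes an edge $e$ and rotates its ends with orders $p,p'$, then $y\ell_e\in\frac1{pp'}\mathbb Z$. If $p'=1$, the denominator of $y\ell_e$ is exactly $p$. This is seen from the action on the smoothing parameter.

In particular, if $A_b\le2$ then all orbit sizes and rotation orders are bounded, so all lengths over $b$ are bounded below by an absolute constant. A bad point with smooth fibre has $A_b\ge n/4-2$. Thus, writing $L_b$ for the total length over $b$, the sum $A_b+L_b$ is bounded below at every bad point.

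Call a component *inert* if $\varphi$ fixes it pointwise. Let $J_b$ be the degree of $N$ on the other components, that is, the sum of their numbers $\operatorname{val}(v)-2$. We claim that
$$J_b=O(A_b+L_b). \tag{5}$$
By (a) and (b), the vertices moved by $\varphi$ contribute $O(A_b+1)$. By (c), a rotated vertex contributes $O(1+\text{its age})$, so it remains to count the rotated vertices. They lie in the subtree of vertices preserved by $\varphi$, which we may assume has more than two vertices. A rotated interior vertex of this subtree has age $\ge\frac12$, and at most two neighbours in it. A rotated end vertex is adjacent either to such a vertex or to an inert one. In the latter case its age plus the length of the joining edge is $\ge\frac12$, by (c) and (d). This proves (5).

Now suppose $c>0$, and let $\mu<\deg K/c$. By Kleiman's theorem applied to the projectivization of $K$, on some finite cover of $B$ the bundle $K$ has a line subbundle of degree $>\mu$. A section of $E^\sharp$ has integral order along an inert component, and hence no pole there. So after base change
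$$2\omega+D+\Gamma-\mu f$$
is numerically effective in the sense of being equivalent to an effective divisor. Here $f$ is a fibre, and $\Gamma$ is the part of the bad fibres supported on the non-inert components. Intersecting with $N$ gives
$$\mu(n-2)\le2(\psi-L)+\sum J_b.$$
Together with (4) and (5), this yields
$$2h-2+s\ge(1-O(\xi))\Big(\psi+\sum A_b\Big)-L. \tag{6}$$

## §3. Resolvents

Let $\rho$ be an irreducible representation of $S_k$ of dimension $r$. It defines a bundle $V=(\mathcal O_Y\otimes\rho)^{S_k}$ on each smooth fibre $\mathbb P^1$, with an irreducible logarithmic connection. We first show that, at a general point of $Z$, consecutive degrees in the splitting $V=\bigoplus\mathcal O(d_i)$ differ by at most $c+1$.

Work over a smooth variety $U$, étale over the locus of branch sets of $Z$, on which the splitting type is constant. Let $F\subset V$ be the sum of the summands above a gap of size $d$. It forms a subbundle on the total space $P\to U$. As the connection is flat on $P$, the second fundamental form of $F$ is a section
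$$\beta\in H^0\big(\mathrm{Hom}(F,V/F)\otimes\Omega_P(\log D)\big).$$
By irreducibility, $\beta$ is nonzero on each fibre.

For a section $u$ of $\mathrm{Hom}(V/F,F)\otimes\omega$, the quadratic differential $\operatorname{tr}(u\beta)\in H^0(\omega^2(D))$ lifts to $\Omega_P(\log D)\otimes\omega$. It is therefore killed by the connecting map to $\Omega_U\otimes H^1(\omega)$. This map is the codifferential of $U\to M_{0,n}$, and its kernel has dimension $c$. A nonzero entry of $\beta$ produces at least $d-1$ independent such differentials. Thus $d\le c+1$, and
$$\max d_i-\min d_i\le r(c+1). \tag{7}$$

Let $\chi$ and $\chi_3$ be the traces on $\rho$ of a transposition and a 3-cycle, divided by $r$. For $r>1$ and a transposition $\tau$, the operator
$$u(\tau)=(\tau-\chi)/\sqrt{1-\chi^2}$$
is a unit vector for the inner product $\operatorname{tr}(xy)/r$. The product $\langle u(\tau),u(\tau')\rangle$ equals
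$$\lambda=\frac{\chi_3-\chi^2}{1-\chi^2}$$
if $\tau,\tau'$ overlap in one letter. Call it $\lambda'$ if they are disjoint. Since $\sum u(\tau)=0$,
$$1+2(k-2)\lambda+\binom{k-2}2\lambda'=0. \tag{8}$$

For an edge with $j\le4$, let $\bar u_e$ be the average, under conjugation by $G_e$, of the sum of the $u(\tau_i)$ over the simple marks on its small side. Put
$$\gamma_e=|\bar u_e|^2+\tfrac8{27}(1-\lambda)$$
if the small side consists of two simple marks with overlapping monodromies, and $\gamma_e=|\bar u_e|^2$ otherwise. For $j>4$ put $\gamma_e=0$. We shall prove that, if $r\le2^k$ and $1-\chi^2\ge1/k$, then
$$\psi'+O(\xi)\psi\ge\sum\gamma_e\ell_e. \tag{9}$$

To this end we modify the trivial bundle $\mathcal O_Y\otimes\rho$ along certain divisors, with rational exponents. This makes sense on a smooth surface, birational to a Galois cover of $X$ dominating $Y$, obtained by adjoining roots of their local equations. We enlarge $T$ so that the general fibre of this surface is connected.

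First, along the part of the preimage of a simple section where the inertia is $\tau$, twist each eigenspace of $(\tau-\chi)/4$ by its eigenvalue times the pullback of the section. The result has $c_1=0$ and
$$2\,\mathrm{ch}_2=-\frac{r(1-\chi^2)}{16}\,\psi'.$$

Next take the edges with $j\le4$, working from the innermost outwards. Let $\Theta_e$ be the vertical divisor supported on the small side, with $\Theta_e.s_i=\ell_e$ for the marks on that side and degree zero on all components other than the two ends of $e$. Then
$$\Theta_e^2=-\ell_e,\qquad \Theta_e.\Theta_{e'}=0\quad(e\ne e'),\qquad \Theta_e.N=(j-1)\ell_e.$$
Near a connected component of the preimage of $\Theta_e$, our bundle splits according to the isotypic components of $\rho$ under the stabilizer $G_e$. Let $x$ be the eigenvalue of $\frac14\sqrt{1-\chi^2}\,\bar u_e$ on one of these, of rank $r_x$. That summand has degree $r_xx\ell_e$ on $\Theta_e$. Twisting it by $x\Theta_e$ increases $2\,\mathrm{ch}_2$ by $r_xx^2\ell_e$. The total gain at $e$ is $r(1-\chi^2)|\bar u_e|^2\ell_e/16$.

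For two overlapping simple marks we make one more modification before proceeding outwards. After the leaf carrying them is contracted, the cover is locally pulled back from $x=y^3-3zy$. Its Galois closure is
$$y_1y_2=z,\qquad x=y_1^3+y_2^3,$$
and $Y$ is locally the blowup of this along $(y_1,y_2,\sqrt z)$. The group $S_3$ acts on the $(y_1,y_2)$-plane by its 2-dimensional representation. So the vector $(y_1,y_2)$ spans a line subbundle of that representation near the preimage of the leaf.

This line bundle has degree $-2$ on the conic covering the leaf, hence normalized degree $-\frac13$. Over the two branch points it lies in the $+1$-eigenspace of the inertia. After the previous twists it therefore has degree $-\frac13+\frac12=\frac16$, and its quotient has degree $-\frac16$. Twist the sub by $\frac16\Theta_e$ and the quotient by $-\frac16\Theta_e$, in each copy of the representation. These copies have total rank $\frac23(1-\chi_3)r$, so $2\,\mathrm{ch}_2$ gains $(1-\chi_3)r\ell_e/54$. The splittings used at outer edges are not disturbed.

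We end with a bundle $\mathcal V$ having $c_1=0$ and
$$2\,\mathrm{ch}_2(\mathcal V)=\frac{r(1-\chi^2)}{16}\Big(\sum\gamma_e\ell_e-\psi'\Big). \tag{10}$$
On the generic fibre, $\mathcal V$ agrees with a twist of the pullback of $V$, except at the $m$ special points, where they differ by modifications of depth $<1$. Its Harder–Narasimhan filtration is Galois invariant. By (7), its slopes $\mu_1>\dots>\mu_l$ thus satisfy
$$\mu_1-\mu_l\le r(c+1)+m.$$
Extend the filtration to saturated subsheaves $F_i\subset\mathcal V$. Let $r_i$ and $r_i\eta_i$ be the rank and first Chern class of $F_i/F_{i-1}$.

A torsion-free sheaf on a fibred surface which is semistable on the generic fibre satisfies $2\,\mathrm{rk}\cdot\mathrm{ch}_2\le c_1^2$ (Bogomolov; see [HL, 7.3.3]). The class $\eta_i-\mu_iN/(n-2)$ has degree zero on fibres, so its square is $\le0$. Since $N^2\ge0$, we get
$$2\,\mathrm{ch}_2(\mathcal V)\le\sum r_i\eta_i^2\le\frac2{n-2}\sum r_i\mu_i\,\eta_i.N=\frac2{n-2}\sum_{i<l}(\mu_i-\mu_{i+1})\,c_1(F_i).N. \tag{11}$$
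A subsheaf of the trivial bundle has $c_1.N\le0$. The horizontal twists do not affect this, because $N.s_i=0$, and the vertical exponents are bounded. Hence $c_1(F_i).N\le O(rL)$. Now (10) and (11) give (9).

We use two representations. The standard one has $\lambda=(k-5)/(4(k-2))>0$. The other has partition $(\lceil k/2\rceil,\lfloor k/2\rfloor)$. It is the representation $(l,l)$ of $S_{2l}$, with $l=\lceil k/2\rceil$, or its restriction to $S_{2l-1}$. The Jucys–Murphy element $\sum_{i<2l}(i\ 2l)$ acts on it as the scalar $l-2$. Taking the trace of this element and of its product with $(1\ 2l)$, we find
$$(2l-1)\chi=l-2,\qquad 1+(2l-2)\chi_3=(2l-1)\chi^2.$$
So here $\lambda=-1/(2l-2)\le-1/(k-1)$.

Both representations satisfy the hypotheses of (9), and $\gamma_e$ is affine in $(\lambda,\lambda')$. Taking a convex combination and using (8), we may assume from now on that (9) holds with
$$\lambda=-\frac{0.55}{k-2}\ge-0.11,\qquad \lambda'=0.1\Big/\binom{k-2}2. \tag{12}$$
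The lower bound on $\lambda$ is where we use $k\ge7$.

The average $\bar u$ of the $u(\tau)$ over the transpositions of a block of $y$ letters has
$$|\bar u|^2=\Big(1+2(y-2)\lambda+\binom{y-2}2\lambda'\Big)\Big/\binom y2.$$
For $y=2,3,4,5$, this is at least
$$1,\qquad0.26,\qquad0.093,\qquad0.034. \tag{13}$$
Averages over disjoint blocks have product $\lambda'>0$.

## §4. The index theorem

Let $M=\binom k2$, and consider the Euclidean space of functions of mean zero on the set of transpositions. For a transposition $\tau$, let $v(\tau)$ be the unit vector along the projection of the indicator function of $\tau$. For any other $\sigma\ne1$, let $v(\sigma)$ be the unit vector along the projection of the indicator function of the transpositions commuting with $\sigma$, or $0$ if there are none. Then
$$\langle v(\tau),v(\tau')\rangle=-\frac1{M-1}\quad(\tau\ne\tau'),\qquad\langle v(\sigma),v(\tau)\rangle\ge\frac1M\quad(\sigma\tau=\tau\sigma). \tag{14}$$

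Let $\zeta$ be the vector-valued divisor on $Y$ obtained from the pullback of $D$ by multiplying the part with inertia generator $\sigma$ by $v(\sigma)$. It has degree zero on fibres, and $\zeta^2\ge-\psi$. By the Hodge index theorem, applied to each coordinate, $(\zeta+\Gamma)^2\le0$ for every vector-valued vertical divisor $\Gamma$.

Consider a connected union $U$ of components of a fibre of $X$, with monodromy group $G_U$. Let $\bar v_U$ be the $G_U$-average of the sum of the vectors of its marks, and put $C_U=\sum1/\ell_e$, summed over the edges leaving $U$. The preimage of $U$ has $k!/|G_U|$ connected components. Before division by $k!$, each has self-intersection $-|G_U|C_U$, and meets $\zeta$ in a conjugate of $|G_U|\bar v_U$. Give it the corresponding conjugate of $\bar v_U/C_U$ as its coefficient in $\Gamma$. We obtain
$$\psi\ge\sum_b\mathcal E_b,\qquad\mathcal E_b=\max\sum_U|\bar v_U|^2/C_U, \tag{15}$$
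the maximum being over collections of pairwise disjoint $U$ in the fibre over $b$.

## §5. Bad fibres

Write
$$\psi=0.502\,\psi'+0.001\,\psi+(0.497\,\psi'+0.999\,\psi'').$$
Apply (9), (15) and (2) to the three terms, keeping only the small sides in (2). Then (3) and (6) give
$$2h-2\ge\xi\psi+\sum_{b\ \mathrm{bad}}(\Lambda_b-1), \tag{16}$$
where
$$\Lambda_b=\sum_{e\text{ over }b}a_e\ell_e+0.001\,\mathcal E_b+(1-O(\xi))A_b,$$
$$a_e=w_j\big(0.497j'+0.999j''-O(\xi)j\big)-1+0.502\,\gamma_e+\begin{cases}10&j''\ge2,\\0&j''\le1.\end{cases}$$
Since $\psi>0$, part (i) will follow once we show that $\Lambda_b\ge1$ at every bad point.

Up to $O(\xi)$, formulae (12) and (13) give these lower bounds.

| small side | $a_e\ge$ |
|---|---|
| two simple marks, equal | $2.002$ |
| two simple marks, overlapping | $0.68$ |
| two simple marks, disjoint | $0.998+1.004\lambda'$ |
| one simple and one special mark | $0.496$ |
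| the same, with $\sigma_e^2$ central in $G_e$ | $0.62$ |
| the same, with $\sigma_e$ central in $G_e$ | $0.998$ |
| three simple marks generating $S_4$ | $0.91$ |
| two simple marks and one special mark | $0.99$ |
| the same, with $\sigma_e$ central in $G_e$ | $1.5$ |
| all other cases | $1.25$ |

For the overlapping pair, $\gamma_e=\frac43(1+2\lambda)+\frac8{27}(1-\lambda)\ge1.368$. In the fifth and ninth lines, the conjugates in $G_e$ of the simple monodromies lie in a group generated by two transpositions, so that $\gamma_e\ge0.26$ and $\gamma_e\ge1.04$ respectively.

We also note that:

- $a_e\ge4.9$ for three equal simple marks;
- $a_e\ge3$ for four simple marks if $G_e$ is generated by two transpositions;
- $a_e\ge1.9$ if $j\ge6$, and $a_e\ge10$ if $j''\ge2$;
- $a_e\ge j/20$ always.

Suppose now that $\Lambda_b<1$. Then $A_b\le2$, so the lengths are bounded below by §2. Since $a_e\ge j/20$, the number of edges and all the $j_e$ are bounded. Hence one component $v_0$ carries all but $O(1)$ of the marks. It is inert by (b) and (c). As $b$ is bad, $v_0$ is not the whole fibre.

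The monodromy group of $v_0$ is $S_k$. For otherwise it misses some transposition $\tau$, and (14) gives
$$\langle v(\tau),\bar v_{v_0}\rangle\le-\frac{n-m-O(1)}{M-1}+m\le-\frac n{k^2}.$$
Since $C_{v_0}=O(1)$, this would force $0.001\,\mathcal E_b>1$.

We may now use (15) for the leaves with two marks instead. This adds $0.001|\bar v_U|^2$ to their coefficients $a_e$, and we keep the same notation. By (14), the coefficients in the third and sixth lines of the table become at least $1+0.002/M-O(\xi)$. By (1), they exceed 1.

Choose a coordinate on $\mathbb P^1$ by means of three marks on $v_0$. For small $t\ne0$, the marks not on $v_0$ lie in disjoint small discs, one for each edge at $v_0$. Going around $t=0$ is a braid supported in these discs. It preserves the cover, and the branch set has no symmetries, so it changes the monodromy representation only by a conjugation. The conjugating element centralizes the monodromy $S_k$ of the complement of the discs, and so is trivial. Thus *in each disc the braid fixes the tuple of monodromies.*

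Take an edge $e$ at $v_0$. Let $v$ be its other end, and $p\ge1$ the order of $\varphi$ on $v$. By (d), $\ell_e=y/p$ in lowest terms. If $p\ge2$, one fixed point of $v$ is the node $e$, and we call the other one the *centre*.

Any orbit of $p$ further edges at $v$, together with their far ends, contributes at least $\frac13$ to $\Lambda_b$. Indeed, if $\varphi^p$ rotates such an end with order $p'$, then (b) and (d) bound the contribution below by $a_{e'}/p'$ plus $1-O(\xi)$ times the age there. For $p'=1$ this is $\ge0.49$. For $p'=2$ we have $a_{e'}>2/3$, because a simple mark cannot be exchanged with a special one. For $p'\ge3$ the age is $\ge\frac13$ and $a_{e'}\ge0.9$.

There are three cases.

*Case 1: $j=2$.* If both marks are simple, the braid is the $2\ell_e$-th power of a half twist. So $2\ell_e$ is divisible by $1$, $2$ or $3$, according as the transpositions are equal, disjoint or overlapping. In each case $a_e\ell_e>1$.

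If exactly one mark is special, then $\ell_e$ is an integer and the braid acts as conjugation by $\sigma_e^{\pm\ell_e}$. So this element is central in $G_e$, and the table gives $a_e\ell_e>1$ for $\ell_e=1$, $\ell_e=2$ and $\ell_e\ge3$. If both marks are special, $a_e\ell_e\ge5$.

*Case 2: $j\ge3$ and $a_e\ge1.2$.* We may assume $p\ge2$. By (c), the sum of $a_e/p$ and the age at $v$ is at least $1.05$, unless $q=1$, $p\le3$ and the centre is neither a mark nor a node. So assume the latter.

If $y\ge2$, the contribution is at least $1.8$ for $p=2$, and at least $0.8+\frac13-O(\xi)$ for $p=3$. So let $y=1$. All the marks are simple: a lone special mark would have to lie on the side of the centre, and two would give $a_e\ge10$.

The braid rotates the $p$ branches at $v$ by one step, so $G_e$ is the group of any one of them. For $j=3$ the three transpositions are then equal, and $a_e/3>1$. For $j=4$, the group $G_e$ is generated by two transpositions, and $a_e/2>1$. For $j\ge6$ there is a further orbit of edges. We then get at least $0.95+\frac13$ if $p=2$, and at least $0.63+\frac23-O(\xi)$ if $p=3$.

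*Case 3: $j\ge3$ and $a_e<1.2$.* Here $j=3$ and $a_e\ge0.9$. If $v$ has a second node, then $p=1$ and $\Lambda_b\ge0.9+\frac13$. Otherwise the $p$-th power of the braid is the $y$-th power of the full twist, so $\sigma_e^y$ is central in $G_e$.

If the marks are simple, then $G_e=S_4$ and $\sigma_e$ is a 4-cycle. Hence $y\ge4$ and $a_e\ell_e\ge1.2$. If one mark is special, then $p\le2$, and $y=1$ is excluded by the ninth line of the table. Hence $\ell_e\ge\frac32$ and $a_e\ell_e>1$.

Every case contradicts $\Lambda_b<1$. Thus (16) gives $2h-2>0$, which proves (i).

Finally, let $Z$ be as in (ii), with $\dim Z\ge2g-1$, and let $k$ be the gonality of its general member. Curves mapping with degree $\ge2$ onto a curve of positive genus depend on at most $2g-2$ moduli. So a pencil of degree $k$ cannot factor through a curve of positive genus, and by minimality it cannot factor through $\mathbb P^1$. Its monodromy group is therefore primitive.

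The pencil has $n\ge\dim Z+3$ branch points, and $n+m\le2g+2k-2$, so some branch point is simple. A primitive group containing a transposition is $S_k$. Also $\nu<2k$, and $k\le\log g$ gives $2^k\le g^{0.7}$. For large $g$, part (i) therefore excludes $k\ge7$. So $Z$ lies in the hexagonal locus, which has dimension $2g+7$. This proves (ii).

## References

[ACV] D. Abramovich, A. Corti, A. Vistoli: 'Twisted bundles and admissible covers'. Comm. Algebra **31** (2003), 3547–3618.

[AC] E. Arbarello, M. Cornalba: 'Footnotes to a paper of Beniamino Segre'. Math. Ann. **256** (1981), 341–362.

[ACG] E. Arbarello, M. Cornalba, P. Griffiths: 'Geometry of algebraic curves II'. Springer.

[BHH] I. Biswas, V. Heu, J. Hurtubise: 'Isomonodromic deformations of logarithmic connections and stability'. Math. Ann. **366** (2016), 121–140.

[CC] A. Castorena, C. Ciliberto: 'On a theorem of Castelnuovo and applications to moduli'. Kyoto J. Math. **51** (2011), 633–645.

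[CVZ] W. Castryck, F. Vermeulen, Y. Zhao: 'Scrollar invariants, syzygies and representations of the symmetric group'. arXiv:2201.06322.

[DP] A. Deopurkar, A. Patel: 'Syzygy divisors on Hurwitz spaces'. Contemp. Math. **703** (2018), 209–222.

[F] G. Farkas: 'The covering genus of the moduli space of curves'. arXiv:2612.11623.

[FM] G. Farkas, S. Mullane: 'On the Kodaira dimension of Hurwitz spaces'. arXiv:2101.12264.

[HM] J. Harris, D. Mumford: 'On the Kodaira dimension of the moduli space of curves'. Invent. Math. **67** (1982), 23–86.

[HL] D. Huybrechts, M. Lehn: 'The geometry of moduli spaces of sheaves'. Cambridge.

[K] Vik. S. Kulikov: 'On Chisini's conjecture'. Izv. Math. **63** (1999), 1139–1170.

[LL] A. Landesman, D. Litt: 'Geometric local systems on very general curves and isomonodromy'. J. Amer. Math. Soc. **37** (2024), 683–729.

[M] A. Moriwaki: 'Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves'. J. Amer. Math. Soc. **11** (1998), 569–600.

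[ST] F.-O. Schreyer, F. Tanturri: 'Matrix factorizations and curves in $\mathbb P^4$'. arXiv:1611.03669.

[S] Z. Stankova-Frenkel: 'Moduli of trigonal curves'. J. Algebraic Geom. **9** (2000), 607–662.
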